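\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}[proposition]{Definition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\height}{\mathrm{Ht}}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pic}{Pic}

\title{Stronger lower bounds for heights on 100\% of odd hyperelliptic Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $J_f$ be the Jacobian of the curve $y^2=f(x)=x^{2g+1}+c_2x^{2g-1}+\dots+c_{2g+1}$. Laga and Thorne proved that for $100\%$ of $f\in\Z[x]$, ordered by $\height(f)=\max|c_i|^{1/i}$, every nonzero point of $J_f(\Q)$ has naive height at least $(g-\epsilon)\log\height(f)$. We replace the constant $g$ by $2g+2-2/(2g+1)$, and by $11/2$ when $g=1$. For the canonical height we improve the known constant $(3g-1)/2$ to $g(g+1)/2$, and to $13/4$ when $g=1$. The main new tool is a pencil of quadrics attached to a rational point, which nearly determines the curve.
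\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{Context.} Fix $g\geq1$. To a polynomial
\[ f(x)=x^{2g+1}+c_2x^{2g-1}+\dots+c_{2g+1}\in\Z[x] \]
with discriminant $\Delta(f)\neq0$ we attach the smooth projective curve $C_f$ with affine equation $y^2=f(x)$, its point at infinity $P_\infty$, and its Jacobian $J_f$. Put $\height(f)=\max_i|c_i|^{1/i}$, and write $\cF(X)$ for the set of such $f$ with $\height(f)<X$. Then
\[ \#\cF(X)\asymp X^n,\qquad n:=g(2g+3). \]
A property holds \emph{for $100\%$ of $f$} if the proportion of $\cF(X)$ having it tends to $1$ as $X\to\infty$.

A point $P\in J_f(\Q)$ is the class of a unique divisor $P_1+\dots+P_m-mP_\infty$ with $m$ minimal. The integer $m\leq g$ is its \emph{Mumford degree}, and $U(x)=\prod(x-x(P_i))\in\Q[x]$ is its \emph{Mumford polynomial}. The naive height $h^\dagger(P)$ is the logarithmic Weil height of the coefficient vector of $U$. The main theorem of Laga and Thorne \cite{LT1} says that for $100\%$ of $f$, every nonzero $P\in J_f(\Q)$ satisfies
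\[ h^\dagger(P)>(g-\epsilon)\log\height(f). \]

\paragraph{Results of this paper.} We more than double this constant in every genus. Define
\[ \kappa_1=\frac{11}{2},\qquad \kappa_g=\frac{2g(2g+3)}{2g+1}=2g+2-\frac{2}{2g+1}\quad(g\geq2). \]

\begin{theorem}\label{thm_main}
For every $g\geq1$ and $\epsilon>0$,
\[ \lim_{X\to\infty}\frac{\#\{f\in\cF(X)\colon \exists P\in J_f(\Q)-\{0\},\ h^\dagger(P)\leq(\kappa_g-\epsilon)\log\height(f)\}}{\#\cF(X)}=0. \]
\end{theorem}

Since $\kappa_g>2g+1$, for $100\%$ of $f$ the Mumford polynomial of every nonzero rational point has larger Weil height than $f$ itself. For points of smaller Mumford degree the gain is greater.

\begin{theorem}\label{thm_degree}
Let $g\geq2$, $1\leq m\leq g$ and $\epsilon>0$. For $100\%$ of $f$, every $P\in J_f(\Q)-2J_f(\Q)$ of Mumford degree at most $m$ satisfies
\[ h^\dagger(P)>\Big(\frac{2g(2g+3)}{2m+1}-\epsilon\Big)\log\height(f). \]
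If $2m<g$, the same holds for every nonzero $P\in J_f(\Q)$ of Mumford degree at most $m$.
\end{theorem}

We also treat the canonical height $\hat h_\Theta$ attached to the symmetric theta divisor. When $g=1$, it is normalised so that $\hat h_\Theta-\frac12h^\dagger$ is bounded.

\begin{theorem}\label{thm_canonical}
Let $\epsilon>0$. For $100\%$ of $f$, every nonzero $P\in J_f(\Q)$ satisfies
\[ \hat h_\Theta(P)>\Big(\frac{g(g+1)}{2}-\epsilon\Big)\log\height(f). \]
When $g=1$, the constant $g(g+1)/2$ may be replaced by $13/4$.
\end{theorem}

As $|\Delta(f)|\ll\height(f)^{2g(2g+1)}$, it follows that $\hat h_\Theta(P)>\frac18\log|\Delta(f)|$ for $100\%$ of $f$. This is a density $1$ form of the Lang--Silverman inequality with a constant independent of the genus.

\paragraph{Methods.} Let $G\in\Z[x]$ be the primitive multiple of $U$ with positive leading coefficient. That coefficient is a square, so there are $O(H^{m+1/2})$ possible $G$ of degree $m$ with coefficients at most $H$. Theorem \ref{thm_degree} would be immediate if $G$ determined $f$. The difficulty is that we cannot bound well enough the number of $f$ lying over a given $G$ when the roots of $G$ cluster, at some place, around a root of $f$.

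We therefore refine $G$ to a pair of integral symmetric $m\times m$ matrices $(a,b)$ with $\det(xa-b)=\pm G$, together with a Euclidean norm. We call this a \emph{metrised pencil}. The proof rests on two facts.
\begin{itemize}
\item There are hardly more metrised pencils than polynomials: their number is $O(H^{m+1/2+\epsilon})$.
\item If points on $C_f$ and $C_{\tilde f}$ give the same metrised pencil, and finitely many signs agree, then $f\tilde f$ is congruent modulo $G$ to the square of a small integral polynomial. When $G$ is large and $\tilde f\neq f$, this produces a very short vector in the lattice that \cite{LT1} attaches to the point on $C_f$. The equidistribution theorem of \cite{LT1} shows that such vectors are rare.
\end{itemize}
Points of $2J_f(\Q)$ are not covered by that equidistribution theorem, and we count them separately. For Theorem \ref{thm_canonical}, we express $\hat h_\Theta(P)$ in terms of the covolume of a rank $g$ sublattice of the lattice of \cite{LT1}.

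\paragraph{Relation to existing results.} For $g\geq2$, we know of no earlier improvement of the constant $g$. For rational points of the curve itself, \cite[Theorem 1.2]{LT1} gives the constant $2g-1$. Theorem \ref{thm_degree} replaces it by $2g(2g+3)/3$ when $g\geq3$. In the sequel \cite[Theorem 1.4]{LT2}, Laga and Thorne prove Theorem \ref{thm_canonical} with the constant $(3g-1)/2$. They also show that the naive height of the Kummer embedding dominates $h^\dagger$, so Theorem \ref{thm_main} applies to that height too. For $g=1$, Le Boudec \cite{LB} obtained $7/4$ for the canonical height, by a count that gives $7/2$ for $h^\dagger$.

The dictionary between pairs of symmetric matrices and self-dual modules over the ring of a binary form is due to Wood \cite{Wood}. It is applied to hyperelliptic curves in \cite{BGW}, and to heights in \cite{LT3}. In those papers the determinant of the pencil defines the curve, whereas here it is the Mumford polynomial of the point. Our count of pencils is an elementary form of the averaging method used in \cite{BG,BSW}. The link between canonical heights and determinants of cohomology goes back to Faltings \cite{Fal}.

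Our constants are not expected to be optimal. One expects Theorem \ref{thm_main} to hold with any constant in place of $\kappa_g$. For $g=1$, Le Boudec \cite[Conjecture 1]{LB} even predicts that $\hat h_\Theta(P)>\height(f)^{1/2-\epsilon}$. We do not prove either statement. For $g\geq2$, the value $\kappa_g$ is the point at which the possible polynomials $G$ become as numerous as the curves, so going further would need a new idea.

\paragraph{Structure of this paper.} In \S\ref{sec_prelim} we state the results of \cite{LT1} that we use, and prove some elementary lemmas. We count metrised pencils in \S\ref{sec_count}. In \S\ref{sec_construct} we construct the pencil of a rational point, and compare two curves that share a pencil. In \S\ref{sec_family} we discard a small set of polynomials $f$. The three theorems are proved in \S\ref{sec_bounds}.

\section{Preliminaries}\label{sec_prelim}

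\subsection{Sizes of polynomials}

For a polynomial $F=\sum F_ix^i$ and $\rho>0$, put $|F|_\rho=\max_i|F_i|\rho^i$. Up to factors depending only on the degree, this equals the maximum of $|F|$ on the circle $|x|=\rho$. It also equals $|F_{\deg F}|\prod\max(\rho,|\alpha|)$ up to such factors, the product being over the roots of $F$. In particular $|F\tilde F|_\rho\asymp|F|_\rho|\tilde F|_\rho$. We write $F^*(z)=z^{\deg F}F(1/z)$.

Inside proofs, $\epsilon$ in an exponent denotes an arbitrarily small positive number, which may change from line to line. Implied constants may depend on $g$ and $\epsilon$.

\subsection{The lattice of a rational point}\label{subsec_lattice}

Suppose that $f$ is irreducible. Let $A_f=\Q[x]/(f)=\Q(\theta)$, let $\cO_f$ be its ring of integers, and let $\omega$ run over the complex roots of $f$. The linear form $\tau(u)=\tr(u/f'(\theta))$ extracts the coefficient of $\theta^{2g}$, and $\Z[\theta]$ is self-dual for the pairing $\tau(uv)$.

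Let $P\in J_f(\Q)$ have Mumford polynomial $U$ of degree $m$. Let $M\geq1$ be the least integer such that $G=MU\in\Z[x]$, so that $h^\dagger(P)=\log|G|_1$. Define a bilinear form on $A_f$ and a norm on $A_f\otimes\R$ by
\[ (u,v)_P=(-1)^m\tau\big(uv/U(\theta)\big),\qquad \|u\|_P^2=\sum_\omega\frac{|u(\omega)|^2}{|U(\omega)f'(\omega)|}. \]

\begin{theorem}[\cite{LT1}]\label{thm_LT}
\begin{enumerate}
\item The integer $M$ is a square $N^2$. The map $P\mapsto\delta(P):=(-1)^mG(\theta)$ induces an injective homomorphism $J_f(\Q)/2J_f(\Q)\to A_f^\times/(A_f^\times)^2$.
\item There is a $\theta$-stable lattice $M_P\leq A_f$, self-dual for $(\cdot,\cdot)_P$, in which $NU(\theta)$ is a primitive vector. It has a basis whose Gram matrix has ones on the anti-diagonal and zeros elsewhere.
\item Consider the irreducible $f$ for which there are $P\in J_f(\Q)-2J_f(\Q)$ and a nonzero $u\in M_P$ with $\|u\|_P<\eta$. The upper density of this set tends to $0$ as $\eta\to0$.
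\end{enumerate}
\end{theorem}

Parts (1) and (2) are \cite[Corollary 4.5, Proposition 4.6, Theorem 4.10]{LT1}. Part (3) is \cite[Corollary 3.11]{LT1}, applied to the integral orbit defined by $M_P$, whose reduction covariant is $\|\cdot\|_P$. Note that $M_P$ has covolume $1$ for this norm.

\subsection{Elementary lemmas}

\begin{lemma}\label{lem_selfdual}
In a nondegenerate quadratic space over $\Q$ or $\Q_p$, let $R$ be a self-dual lattice, and let $\Lambda$ be a lattice contained in its dual $\Lambda^\vee$. Then $\Lambda+(R\cap\Lambda^\vee)$ is self-dual.
\end{lemma}
\begin{proof}
Its dual is $\Lambda^\vee\cap(R+\Lambda)=(\Lambda^\vee\cap R)+\Lambda$.
\end{proof}

For a tuple $\lambda=(\lambda_1\leq\dots\leq\lambda_m)$ of positive numbers, put $\cN(\lambda)=\prod_{r<s}\lambda_s/\lambda_r$.

\begin{lemma}\label{lem_bases}
Let $I$ be a Euclidean lattice of rank $m$. There is a nondecreasing tuple $\lambda$ of integral powers of $2$, comparable to the successive minima of $I$, such that $I$ has $\gg\cN(\lambda)$ bases with $\|e_i\|\leq\lambda_i$ for all $i$. We have $\prod\lambda_i\asymp\covol I$, and $\|\sum t_ie_i\|\asymp\max\lambda_i|t_i|$ for each such basis.
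\end{lemma}
\begin{proof}
Start with a reduced basis, and add to $e_s$ any combination $\sum_{r<s}n_{rs}e_r$ with $|n_{rs}|\leq\|e_s\|/\|e_r\|$. This gives enough bases. The remaining assertions follow from Minkowski's second theorem and Cramer's rule.
\end{proof}

We fix such a $\lambda$ for each lattice, call it the \emph{profile}, and call these bases \emph{good}.

\begin{lemma}\label{lem_squares}
Let $u,v\in\Z$ with $v\neq0$. In an interval of length $L\geq1$, there are $O(|v|^\epsilon L^{1/2})$ integers $t$ such that $|u+vt|$ is a square.
\end{lemma}
\begin{proof}
Fix the sign in $u+vt=\pm w^2$. Then $w\geq0$ lies in an interval of length at most $(|v|L)^{1/2}$. If $w^2\equiv w_0^2\bmod p^e$, then $w\equiv\pm w_0\bmod p^{\lceil e/2\rceil}$. So $w$ lies in $O(|v|^\epsilon)$ classes to a modulus which is at least $|v|^{1/2}$.
\end{proof}

\begin{lemma}\label{lem_norms}
Fix $c>0$ and let $B\geq1$. The quadratic forms $Q$ on $\R^m$ with $Q(y)\geq c|y|^2$ and $\det Q\leq B$ fall into $O(B^{(m-1)/2+\epsilon})$ classes, such that two forms in the same class have bounded ratio.
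\end{lemma}
\begin{proof}
Complete the square repeatedly, always starting with the largest diagonal entry. After permuting the variables, we obtain $Q=\sum_i\tau_i^2(y_i+\sum_{j>i}\nu_{ij}y_j)^2$, with $|\nu_{ij}|\leq1$, $\tau_i^2\geq c$ and $\prod\tau_i^2\leq B$. Round $\tau_i$ to a power of $2$, and round $\nu_{ij}$ to a multiple of $c'/\tau_i$, where $c'>0$ is small in terms of $c$ and $m$. This changes $Q$ by a bounded factor. There are $O(B^\epsilon)$ rounded tuples $(\tau_i)$, and for each there are $O(\prod\tau_i^{m-i})=O(B^{(m-1)/2})$ rounded tuples $(\nu_{ij})$.
\end{proof}

\section{Counting metrised pencils}\label{sec_count}

\subsection{The counting theorem}

\begin{definition}\label{def_pencil}
Let $m\geq1$ and $\rho,Z\geq1$. A \emph{metrised pencil of type $(m,\rho,Z)$} consists of a free abelian group $I$ of rank $m$, symmetric bilinear forms $a,b\colon I\times I\to\Z$, and a Euclidean norm $\|\cdot\|$ on $I\otimes\R$, such that:
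\begin{enumerate}
\item $\det(xa-b)$ has degree $m$ and is irreducible over $\Q$;
\item $I$ is contained in a lattice $I^+\leq I\otimes\Q$ which is self-dual for $a$;
\item $|a(u,v)|\leq\|u\|\|v\|$ and $|b(u,v)|\leq\rho\|u\|\|v\|$ for all $u,v$, and $(\covol I)^2\leq Z$.
\end{enumerate}
Two metrised pencils are \emph{$C$-close} if some isomorphism of the triples $(I,a,b)$ changes the norm by a factor between $C^{-1}$ and $C$.
\end{definition}

An automorphism of $(I,a,b)$ commutes with $a^{-1}b$. By (1), it therefore lies in the field $\Q[a^{-1}b]$, and it has square $1$. So the only automorphisms are $\pm1$.

\begin{theorem}\label{thm_count}
There is a constant $C=C(m)$ with the following property. Suppose given a finite family of metrised pencils of type $(m,\rho,Z)$, each of which is $C$-close to at most $\mu$ members of the family. Then the number of members is
\[ \ll_{m,\epsilon}\mu\,(\rho Z)^\epsilon\,Z^{m+1/2}\rho^{m(m+1)/2}. \]
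\end{theorem}

\subsection{An inequality in the cusp}

The profile of a metrised pencil satisfies
\begin{align}
\lambda_i\lambda_{m+1-i}&\geq1\quad(1\leq i\leq m),\label{eq_nondeg}\\
\rho\lambda_i\lambda_{m-i}&\geq1\quad(1\leq i<m).\label{eq_irred}
\end{align}
Indeed, write $a$ and $b$ as matrices in a good basis. If \eqref{eq_nondeg} failed, then $a$ would have a zero block of size $i\times(m+1-i)$, and would be singular. If \eqref{eq_irred} failed, then $a$ and $b$ would share a zero block of size $i\times(m-i)$, and $\det(xa-b)$ would factor.

The number of integral matrices in a box exceeds its volume when some sides are shorter than $1$. For $a$ and $b$, the excess is measured by
\[ E_a(\lambda)=\prod_{i\leq j}\max\big(1,(\lambda_i\lambda_j)^{-1}\big),\qquad E_b(\lambda)=\prod_{i\leq j}\max\big(1,(\rho\lambda_i\lambda_j)^{-1}\big). \]

\begin{lemma}\label{lem_cusp}
If $\lambda$ satisfies \eqref{eq_nondeg}, then $E_a(\lambda)\leq\cN(\lambda)$. If it also satisfies \eqref{eq_irred} and $\lambda_1<1$, then, with $c=\lceil m/2\rceil$,
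\[ E_a(\lambda)E_b(\lambda)\prod_i\lambda_i\leq\max(1,\lambda_c)\,\cN(\lambda). \]
\end{lemma}
\begin{proof}
For $r<s$, define
\[ F_{r,s}=\begin{cases}\dfrac{\lambda_s}{\lambda_r}\min(1,\lambda_r\lambda_{m+1-s})=\min(\lambda_s/\lambda_r,\ \lambda_s\lambda_{m+1-s})&\text{if }r+s\geq m+1,\\[2ex]
\dfrac{\lambda_s}{\lambda_r}\min(1,\rho\lambda_r\lambda_{m-s})=\min(\lambda_s/\lambda_r,\ \rho\lambda_s\lambda_{m-s})&\text{if }r+s\leq m.\end{cases} \]
In the first case, $(i,j)=(m+1-s,r)$ runs once through the pairs with $i\leq j$ and $i+j\leq m$. By \eqref{eq_nondeg}, these include all pairs contributing to $E_a$, and $F_{r,s}\geq1$. This proves the first assertion.

In the second case, $(i,j)=(r,m-s)$ runs once through the pairs with $i\leq j$ and $i+j<m$. By \eqref{eq_irred}, these include all pairs contributing to $E_b$, and again $F_{r,s}\geq1$. Hence $\prod F_{r,s}=\cN/(E_aE_b)$. It suffices to find distinct factors $F_{r,s}$ whose product, multiplied by $\max(1,\lambda_c)$, is at least $\prod\lambda_i$.

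Let $k\geq1$ be the number of $i$ with $\lambda_i<1$. Then $2k\leq m$, by \eqref{eq_nondeg}. For $r\leq k$ we have $F_{r,m+1-r}=\lambda_r\lambda_{m+1-r}$. For $k<s<m-k$ we have $F_{1,s}\geq\lambda_s$, since $\lambda_1<1\leq\lambda_{m-s}$. This accounts for every $\lambda_i$, except for $\lambda_{m-k}$ when $m>2k$. In that case $k<c\leq m-k$. Either $\lambda_{m-k}=\lambda_c$, or $c<m-k$ and $\lambda_{m-k}=\lambda_cF_{c,m-k}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_count}}

The numbers $\lambda_i\lambda_{m+1-i}$ are at least $1$ and have product $O(Z)$. Together with \eqref{eq_irred}, this gives $\lambda_{i+1}/\lambda_i\ll\rho Z$. So there are $O((\rho Z)^\epsilon)$ possible profiles, and we may assume that all members have the same profile $\lambda$.

\paragraph{The case $\lambda_1<1$.} A member with a good basis gives integral symmetric matrices with $|a_{ij}|\leq\lambda_i\lambda_j$ and $|b_{ij}|\leq\rho\lambda_i\lambda_j$. Moreover $|\det a|=[I^+:I]^2$ is a nonzero square. By Lemma \ref{lem_bases}, members giving the same matrices are $C$-close, for a suitable $C$. So each pair of matrices arises at most $2\mu$ times. Put $\Pi=\prod\lambda_i\ll Z^{1/2}$. There are $O(\rho^{m(m+1)/2}\Pi^{m+1}E_b)$ choices for $b$.

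To count the choices for $a$, let $L=\max(1,\lambda_c^2)$, and let $e_i^*$ be the dual basis. The nondegenerate form $a^{-1}$ cannot vanish on the span of $e_c^*,\dots,e_m^*$, which has dimension greater than $m/2$. So $a^{-1}(\ell,\ell)\neq0$ for some $\ell$ of the form $e_i^*$ or $e_i^*+e_j^*$ with $c\leq i<j$ or $\ell=e_m^*$. Fix $\ell$. The integral matrices in the box $|a_{ij}|\leq\lambda_i\lambda_j$ are covered by disjoint segments
\[ \{a_0+t\,\ell\otimes\ell\colon t\in\Z,\ 0\leq t<L\} \]
contained in the doubled box. There are $O(\Pi^{m+1}E_a/L)$ segments. On a segment containing one of our matrices, the determinant is a nonconstant linear function of $t$, with slope bounded by a power of $2\rho Z$. By Lemma \ref{lem_squares}, there are $O((\rho Z)^\epsilon\Pi^{m+1}E_aL^{-1/2})$ choices for $a$.

Dividing by the number of good bases and using Lemma \ref{lem_cusp}, we find that the number of members is
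\[ \ll\mu(\rho Z)^\epsilon\rho^{m(m+1)/2}\,\frac{\Pi^{2m+2}E_aE_b}{L^{1/2}\cN(\lambda)}\leq\mu(\rho Z)^\epsilon\rho^{m(m+1)/2}\,\Pi^{2m+1}. \]
This is the required bound.

\paragraph{The case $\lambda_1\geq1$.} Choose $I^+$ for each member, and fix the index $N=[I^+:I]$. Note that $N^2=|\det a|\leq Z$. In a suitable orthonormal basis of $I\otimes\R$, the form $a$ is diagonal, with entries $t_i$ satisfying $|t_i|\leq1$ and $\prod|t_i|\geq1/Z$. Let $\|\cdot\|_+$ be the norm whose Gram matrix in this basis is diagonal with entries $|t_i|$. Then
\[ Z^{-1/2}\|\cdot\|\leq\|\cdot\|_+\leq\|\cdot\|,\qquad |a(u,v)|\leq\|u\|_+\|v\|_+. \]
The lattice $(I^+,\|\cdot\|_+)$ has covolume $1$ and minimum $\gg1/Z$. So there are $O(Z^\epsilon)$ possibilities for its profile $\lambda^+$, which we also fix. This profile satisfies \eqref{eq_nondeg}.

A good basis of $(I^+,\|\cdot\|_+)$ identifies $I^+$ with $\Z^m$. We count the resulting data in four steps.
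\begin{itemize}
\item There are $O(E_a(\lambda^+))=O(\cN(\lambda^+))$ choices for the matrix of $a$, by Lemma \ref{lem_cusp}.
\item There are $O(N^{m-1+\epsilon})$ choices for the subgroup $I\leq\Z^m$ of index $N$.
\item After the $i$th coordinate is scaled by $\lambda_i^+$, the form $\|\cdot\|^2$ dominates a fixed multiple of the standard form and has determinant $O(Z/N^2)$. By Lemma \ref{lem_norms}, it lies in one of $O((Z/N^2)^{(m-1)/2+\epsilon})$ classes.
\item Given these data, take a good basis of $I$ for any one member that realises them. Every $b$ that occurs has $|b_{ij}|\ll\rho\lambda_i\lambda_j$ in this basis. Since $\lambda_1\geq1$, there are $O(\rho^{m(m+1)/2}Z^{(m+1)/2})$ choices for $b$.
\end{itemize}
Each set of data arises at most $2\mu$ times, and each member has $\gg\cN(\lambda^+)$ good bases. So there are $O(\mu Z^{m+\epsilon}\rho^{m(m+1)/2})$ members for each $N$. Summing over $N\leq Z^{1/2}$ completes the proof. \qed

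\section{Construction and comparison of pencils}\label{sec_construct}

Fix $C_0\geq1$, on which implied constants may now depend. Call $f$ \emph{admissible} if it is irreducible, all the $c_i$ are divisible by $4$, and $C_0^{-1}X\leq|\omega|\leq C_0X$ for every root $\omega$. Since $\sqrt{1+4z}\in\Z[[z]]$, we then have
\begin{equation}\label{eq_sqrt}
(f^*)^{\pm1/2}\in1+z^2\Z[[z]],\quad\text{with coefficient of $z^j$ of size }O_j(X^j).
\end{equation}

By a \emph{triple} $(f,G,\beta)$ we mean the following data:
\begin{itemize}
\item an admissible polynomial $f$;
\item a primitive irreducible $G\in\Z[x]$ of degree $1\leq m\leq g$, whose leading coefficient $M$ is a square;
\item an element $\beta$ of $K=\Q[x]/(G)=\Q(\alpha)$ with $\beta^2=f(\alpha)$.
\end{itemize}
A point of $J_f(\Q)$ with irreducible Mumford polynomial gives a triple. We write $Y=|G|_X$, and $\alpha_j,\beta_j$ for the conjugates of $\alpha,\beta$.

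\subsection{The pencil of a triple}

\begin{proposition}\label{prop_pencil}
Let $1\leq\rho\leq X$. To each triple one can attach a metrised pencil with $I\leq K$ and $\det(xa-b)=\pm G$, of type $(m,\rho,Z)$ for some $Z\ll|G|_\rho/\rho^m$.
\end{proposition}
\begin{proof}
Define forms on $K$ by
\[ a(u,v)=\tr\big(uv/G'(\alpha)\big),\qquad b(u,v)=a(\alpha u,v). \]

\emph{The finite places.} For a prime $p$, write $K\otimes\Q_p=K_0\times K_\infty$, where the factors correspond to the integral and the nonintegral roots of $G$. The second factor is present only if $p\mid M$. Correspondingly $G=G_0G_\infty$ in $\Z_p[x]$, with $G_0$ monic and $G_\infty$ congruent to a nonzero constant modulo $p$.

The ring $R_0=\Z_p[\alpha]\leq K_0$ is self-dual for $a$, by Euler's formula for the dual of a monogenic order, because $G_\infty(\alpha)\in R_0^\times$. Since $\beta^2\in R_0$, the lattice $\beta R_0$ is contained in its dual. By Lemma \ref{lem_selfdual},
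\[ I_0=\beta R_0+\big(R_0\cap(\beta R_0)^\vee\big) \]
is an $R_0$-module which contains $\beta$ and is self-dual for $a$.

In $K_\infty$, put $z=1/\alpha$ and $R_\infty=\Z_p[z]$. As before, $R_\infty$ is self-dual for $\tr(uv/(G^*)'(z))$. Since $G'(\alpha)=-\alpha^{m-2}(G^*)'(z)$, on $K_\infty$ we have
\[ b(u,v)=-\tr\big(z^{m-3}uv/(G^*)'(z)\big). \]
Now $(\beta z^g)^2=f^*(z)/z$, and $f^*(z)\in R_\infty^\times$. So $I_\infty=(\beta z^g)^{m-3}R_\infty$ is self-dual for $b$. The form $a=b(z\,\cdot,\cdot)$ is integral on $I_\infty$. Its determinant has the valuation of the norm of $z$, which is $v_p(M)$.

For almost all $p$ we have $I_0\times I_\infty=\Z_p[\alpha]$. So there is a lattice $I\leq K$ with these completions. On it $a$ and $b$ are integral and $\det a=\pm M$, whence $\det(xa-b)=\pm G$.

We have $a(\alpha^i,\alpha^j)=0$ for $i+j<m-1$, and $a(\alpha^i,\alpha^j)=1/M$ for $i+j=m-1$. As $M$ is a square, $(K,a)$ is a sum of hyperbolic planes and at most one copy of $\langle1\rangle$. It therefore contains a self-dual lattice, and Lemma \ref{lem_selfdual} provides $I^+$.

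\emph{The infinite place.} By the pigeonhole principle, we can choose radii $r_1,r_2\asymp X$, depending on $G$ but not on $f$, such that $3r_1<C_0^{-1}X$, $r_2>3C_0X$, and $G$ has no root in either annulus $r_i/3\leq|t|\leq3r_i$. Then
\begin{equation}\label{eq_annuli}
|G(t)|\asymp Y\quad\text{for }r_i/2\leq|t|\leq2r_i.
\end{equation}
The two annuli separate the complex roots of $G$ into \emph{inner}, \emph{middle} and \emph{outer} roots. Let $K_1$ be the factor of $K\otimes\R$ corresponding to the middle roots, and let $s=\dim_\R K_1$.

Let $R\subset K_1$ be the parallelepiped $\{\sum_{i<s}t_i(\alpha/X)^i\colon|t_i|\leq1\}$. The Gram matrix of $a$ in the basis $(\alpha/X)^i$ has entries $O(X/Y)$, by the residue theorem and \eqref{eq_annuli}. Its determinant is $\pm X^{-s(s-1)}\prod G_2(\alpha_j)^{-1}$, where the product is over the middle roots and $G_2=G/\prod(x-\alpha_j)$. As $|G_2(\alpha_j)|\asymp Y/X^s$, this determinant has absolute value $\asymp(X/Y)^s$.

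For symmetric convex bodies in $K_1$, write $\approx$ if each lies in a bounded multiple of the other, and write ${}^\circ$ for the polar with respect to $(Y/X)a$. We have just shown that $R^\circ\approx R$. Multiplication by $\alpha/X$ maps $R$ into a bounded multiple of itself, since its companion matrix is bounded. The same then holds for multiplication by $f(\alpha)/X^{2g+1}$. Hence $\Lambda=X^{-g-1/2}\beta R$ lies in a bounded multiple of $\Lambda^\circ$. Put
\[ \Omega=\Lambda+(R\cap\Lambda^\circ). \]
As in Lemma \ref{lem_selfdual}, we have $\Omega^\circ\approx\Lambda^\circ\cap(R+\Lambda)\approx\Omega$. Choose a Euclidean norm $|\cdot|_\Omega$ on $K_1$ whose unit ball is $\approx\Omega$. In an orthonormal basis, $(Y/X)a$ is bounded and has bounded inverse. Multiplication by $\alpha/X$ is self-adjoint, so it preserves each of $R$, $\Lambda$, $\Lambda^\circ$ up to a bounded factor. Writing $u_{\mathrm{mid}}$ for the component of $u$ in $K_1$, we obtain
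\begin{equation}\label{eq_middle}
|\alpha u|_\Omega\ll X|u|_\Omega\quad(u\in K_1),\qquad|\beta_{\mathrm{mid}}|_\Omega\ll X^{g+1/2}.
\end{equation}

Finally, for a large constant $C_1$, define a norm on $K\otimes\R$ by
\[ \|u\|^2=C_1\Big(\frac{X^2}{\rho Y}|u_{\mathrm{mid}}|_\Omega^2+\sum_{\alpha_j\text{ not middle}}\max\Big(1,\frac{|\alpha_j|}{\rho}\Big)\frac{|u(\alpha_j)|^2}{|G'(\alpha_j)|}\Big). \]
The inequalities for $a$ and $b$ in Definition \ref{def_pencil} hold. The determinant of $a$ in an orthonormal basis has absolute value $\asymp\prod_j\max(1,|\alpha_j|/\rho)^{-1}$, the product now being over all roots. Hence $(\covol I)^2\asymp M\prod_j\max(1,|\alpha_j|/\rho)\asymp|G|_\rho/\rho^m$.
\end{proof}

\subsection{Two curves with close pencils}

We divide the triples with a given $G$ into \emph{sign classes}, according to the following data.
\begin{itemize}
\item For each outer complex root $\alpha_j$, and each nonintegral root $\alpha_j\in\overline\Q_p$ for each $p\mid M$, record the number $\beta_j\alpha_j^{-g}(f^*)^{-1/2}(1/\alpha_j)$. The series converges, and this number is one of the two square roots of $\alpha_j$.
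\item Choose a holomorphic branch of $\sqrt f$ on $|t|\leq3r_1$. For each inner root, record the sign $\beta_j/\sqrt f(\alpha_j)$.
\end{itemize}
There are at most $2^m$ possibilities at infinity and at each prime dividing $M$. So there are $O(M^\epsilon)$ sign classes.

Suppose that two triples have $C$-close pencils. Then they have the same $G$. The isomorphism between the pencils is $K$-linear and preserves $a$, so it is $\pm1$. Thus the two lattices in $K$ are equal, and the two norms are comparable.

\begin{theorem}\label{thm_pair}
Let $(f,G,\beta)$ and $(\tilde f,G,\tilde\beta)$ be triples in the same sign class, whose pencils are $C$-close. Then there are $q,F\in\Z[x]$ with
\[ q^2-f\tilde f=GF,\qquad\deg(q-f)<2g,\qquad\deg F\leq2g,\qquad|F|_X\ll_C X^{4g+2}/Y. \]
\end{theorem}
\begin{proof}
Let $S(x)=x^{2g+1}(f^*\tilde f^*)^{1/2}(1/x)$, a Laurent series in $1/x$ with integer coefficients, and let $q_1$ be its polynomial part. By \eqref{eq_sqrt}, we have $|q_1|_X\ll X^{2g+1}$ and $\deg(q_1-f)<2g$. As the sign classes agree, $\beta_j\tilde\beta_j=S(\alpha_j)$ at all outer complex roots and at all nonintegral $p$-adic roots. At the inner roots, $\beta_j\tilde\beta_j=S_0(\alpha_j)$, where $S_0$ is a holomorphic square root of $f\tilde f$ on $|t|\leq3r_1$.

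Put $e=\beta\tilde\beta-q_1(\alpha)\in K$. The polynomial $q_2\in\Q[x]$ of degree less than $m$ with $q_2(\alpha)=e$ is
\begin{equation}\label{eq_lagrange}
q_2(x)=\tr\Big(\frac{e\,G(x)}{G'(\alpha)(x-\alpha)}\Big).
\end{equation}

We first show that $q_2\in\Z_p[x]$ for every prime $p$. In $K_0$, both $\beta$ and $\tilde\beta$ lie in $I_0$. So $a(\beta\tilde\beta,R_0)\subset\Z_p$, and hence $e\in R_0$. Also $G(x)/(x-\alpha)\in R_0[x]$. Therefore $K_0$ contributes an element of $\Z_p[x]$ to \eqref{eq_lagrange}. In $K_\infty$ we have $e=(S-q_1)(\alpha)\in R_\infty$, and
\[ \frac1{G'(\alpha)(x-\alpha)}=\frac{z^{m-1}}{(G^*)'(z)(1-xz)}. \]
So the polynomial contributed by $K_\infty$ lies in $\Z_p[[x]]$. This proves that $q_2\in\Z[x]$.

Next let $|x|=r_2$, and put $w_j=1/(G'(\alpha_j)(x-\alpha_j))$. Then
\[ \frac{q_2(x)}{G(x)}=\sum_{\text{inner}}w_jS_0(\alpha_j)-\sum_{\text{inner, middle}}w_jq_1(\alpha_j)+\sum_{\text{outer}}w_j(S-q_1)(\alpha_j)+a\big(\beta_{\mathrm{mid}},(x-\alpha)^{-1}\tilde\beta_{\mathrm{mid}}\big). \]
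Up to constants, the three sums are the integrals of $S_0$, $q_1$ and $S-q_1$ against $dt/(G(t)(x-t))$, over the circles of radii $r_1$, $r_2/2$ and $2r_2$ respectively. For the third, we use that $S-q_1$ is holomorphic outside that circle and vanishes at infinity. By \eqref{eq_annuli}, each sum is $O(X^{2g+1}/Y)$.

For the last term, note that the operator $(x-\alpha)/X$ on $K_1$ is bounded for $|\cdot|_\Omega$ and has determinant of absolute value $\gg1$. So its inverse is bounded. The norms of the two pencils are comparable, so \eqref{eq_middle} applies to $\tilde\beta$ as well as to $\beta$. The last term is therefore $\ll(X/Y)\cdot X^{-1}\cdot X^{2g+1}$. We conclude that $|q_2|_X\ll X^{2g+1}$.

Now put $q=q_1+q_2$. Since $q(\alpha)=\beta\tilde\beta$, Gauss's lemma gives $q^2-f\tilde f=GF$ with $F\in\Z[x]$, and $|F|_X\ll X^{4g+2}/Y$. Since $q-S$ has degree less than $m$, the product $(q-S)(q+S)=GF$ has degree at most $2g+m$.
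\end{proof}

\section{A family of density close to 1}\label{sec_family}

For $\eta>0$, let $\cF_\eta(X)$ be the set of irreducible $f\in\cF(X)$ such that:
\begin{enumerate}
\item[(a)] $|\Delta(f)|\geq\eta X^{2g(2g+1)}$ and $|c_{2g+1}|\geq\eta X^{2g+1}$;
\item[(b)] every positive integer whose square divides $\Delta(f)$ is at most $1/\eta$;
\item[(c)] for every $P\in J_f(\Q)-2J_f(\Q)$, all nonzero vectors of $M_P$ have norm at least $\eta$.
\end{enumerate}

\begin{proposition}\label{prop_density}
We have $\lim_{\eta\to0}\liminf_{X\to\infty}\#\cF_\eta(X)/\#\cF(X)=1$.
\end{proposition}
\begin{proof}
Irreducibility holds for $100\%$ of $f$ \cite[Proposition 5.1]{LT1}. After rescaling, condition (a) removes a semialgebraic region whose volume tends to $0$ with $\eta$. Condition (c) is dealt with by Theorem \ref{thm_LT}.

For (b) we use \cite[Theorem 1.5]{BSW}. It implies that, among all monic polynomials of degree $2g+1$ and height $O(X)$, the proportion with $p^2\mid\Delta$ for some prime $p>X^{1/2}$ tends to $0$. The same follows for $\cF(X)$, on considering the distinct translates $f(x+t)$ with $0\leq t\leq X$. For a prime $p\leq X^{1/2}$, counting residue classes shows that the proportion with $p^2\mid\Delta(f)$ is $O(p^{-2})$. So the primes greater than any fixed $B$ account for upper density $O(1/B)$. For each remaining prime, the density of $f$ with $p^k\mid\Delta(f)$ tends to $0$ as $k\to\infty$.
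\end{proof}

To prove that a property holds for $100\%$ of $f$, it is thus enough to show that, for each fixed $\eta$, it fails for $o(X^n)$ elements of $\cF_\eta(X)$. From now on, implied constants may depend on $\eta$. By (a), the roots of $f\in\cF_\eta(X)$ and their differences all have absolute value $\asymp X$.

\begin{lemma}\label{lem_house}
Let $f\in\cF_\eta(X)$, and let $d=[\cO_f:\Z[\theta]]$, so that $d\leq1/\eta$.
\begin{enumerate}
\item If $u\in\cO_f$, then $du=\xi(\theta)$ for some $\xi\in\Z[x]$ of degree at most $2g$ with $|\xi|_X\ll\max_\omega|u(\omega)|$.
\item For $P\in J_f(\Q)$, the fractional ideal $\Lambda_P=\{u\in A_f\colon u^2/U(\theta)\in\cO_f\}$ satisfies $d\Lambda_P\leq M_P\leq\Lambda_P$.
\item If $P\notin2J_f(\Q)$ and $w\in\cO_f$ lies in $\delta(P)(A_f^\times)^2$, then $\max_\omega|w(\omega)|\gg X^{2g}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is Lagrange interpolation. If $v\in M_P$, then $(v,\theta^iv)_P\in\Z$ for all $i\geq0$, so $v^2/U(\theta)\in\Z[\theta]$. If also $u\in\Lambda_P$, then $uv/U(\theta)\in\cO_f$, so $(du,v)_P\in\Z$. As $M_P$ is self-dual, this proves (2). For (3), write $w=\pm u^2/U(\theta)$ with $u\in\Lambda_P$. Then $\eta^2\leq\|du\|_P^2\ll X^{-2g}\max|w(\omega)|$.
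\end{proof}

\section{Lower bounds for the naive and canonical heights}\label{sec_bounds}

\subsection{The naive height in genus at least 2}

In this subsection $g\geq2$. We replace each $f\in\cF_\eta(X)$ by $4^{2g+1}f(x/4)$, keeping the same notation. The new polynomial defines the same curve and is admissible, for some $C_0$ depending on $\eta$. Its coefficients satisfy $c_j=O(X^j)$, and $h^\dagger$ changes by $O(1)$. Parts (1) and (3) of Lemma \ref{lem_house} remain true, with $d$ replaced by $4^{2g}d$.

Fix $\kappa>0$ and $1\leq m\leq g$. Call $P\in J_f(\Q)$ \emph{small} if $G$ is irreducible of degree $m$ and $|G|_1\leq X^\kappa$. Let $\mathcal S_1$ be the set of $f\in\cF_\eta(X)$ with a small point outside $2J_f(\Q)$, and let $\mathcal S_2$ be the set with a small point in $2J_f(\Q)$. For each $f\in\mathcal S_i$, choose one such point. Given $\rho$, Proposition \ref{prop_pencil} then produces a family of metrised pencils indexed by $\mathcal S_i$.

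\begin{lemma}\label{lem_multiplicity}
Suppose that $f\in\mathcal S_i$ has $Y\asymp X^{2g+2t}$. The number of members of $\mathcal S_i$ whose pencils are $C$-close to that of $f$ is $O(X^{\mu_i(t)+\epsilon})$, where
\[ \mu_1(t)=2g\max(0,1-t),\qquad\mu_2(t)=\sum_{j=0}^{2g}\max(0,g+1-t-j). \]
\end{lemma}
\begin{proof}
These members share the polynomial $G$, are $C^2$-close to one another, and lie in $O(X^\epsilon)$ sign classes. Fix a sign class, and let $f$ now denote any one of its members. For each member $\tilde f$, Theorem \ref{thm_pair} gives polynomials $q$ and $F$ with
\[ q(\theta)^2/G(\theta)=F(\theta)\in\cO_f,\qquad|F(\omega)|\ll X^{2(g+1-t)}. \]
By the bounds on degrees, $q(\theta)$ determines $q$ and $F$, and hence $\tilde f$.

Suppose that $i=1$. Give the real polynomials $r$ of degree less than $2g$ the norm $\max_\omega|r(\omega)|/|G(\omega)|^{1/2}$. The polynomials $q-f$ have norm $O(X^{g+1-t})$. Let $r\neq0$ be the difference of two of them. Each $q(\theta)/\sqrt{G(\theta)}$ is an algebraic integer, so $(-1)^mr(\theta)^2/G(\theta)$ is an algebraic integer in the square class of $\delta(P)$. By Lemma \ref{lem_house}(3), $r$ has norm $\gg X^g$. A packing argument in dimension $2g$ gives the bound.

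Suppose that $i=2$. Then $\delta(P)=u^2$ for some $u\in A_f$. The element $q(\theta)/u$ lies in $\cO_f$, and its conjugates are $O(X^{g+1-t})$. By Lemma \ref{lem_house}(1), there are $O(X^{\mu_2(t)})$ such elements.
\end{proof}

We record a relation satisfied by $f\in\mathcal S_2$. Applying Lemma \ref{lem_house}(1) to a square root of $\delta(P)$, we find $\xi,\Phi\in\Z[x]$ with
\begin{equation}\label{eq_divisible}
\xi^2-\Phi f=(-1)^md^2G,\qquad|\xi|_X\ll Y^{1/2}.
\end{equation}
Here $\Phi\neq0$, because $G$ is irreducible. So $\deg\xi=g+k$ and $\deg\Phi=2k-1$ for some $k\geq1$. In particular
\begin{equation}\label{eq_Y_lower}
Y\gg X^{2g+2k}\geq X^{2g+2}.
\end{equation}

\begin{proposition}\label{prop_main_count}
Suppose that $\kappa<n/(m+1/2)$. Then $\#\mathcal S_1=o(X^n)$. If $2m<g$, then also $\#\mathcal S_2=o(X^n)$.
\end{proposition}
\begin{proof}
At the cost of a factor $O(\log X)$, we may restrict to the members with $Y\asymp X^{2g+2t}$ for a single value of $t$. For $\mathcal S_1$ we can take $t\geq0$, by Lemma \ref{lem_house}(3) with $w=\delta(P)$. For $\mathcal S_2$ we can take $t\geq1$, by \eqref{eq_Y_lower}.

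If $\mu_i(t)=0$, apply Theorem \ref{thm_count} with $\rho=1$ and $Z\asymp X^\kappa$. By Lemma \ref{lem_multiplicity}, there are $O(X^{\kappa(m+1/2)+\epsilon})$ members, which saves a power of $X$.

Otherwise, apply Theorem \ref{thm_count} with $\rho=X$ and $Z\asymp X^{2g+2t-m}$. There are $O(X^{\psi_i(t)+\epsilon})$ members, where
\[ \psi_i(t)=(2m+1)(g+t)-m^2/2+\mu_i(t). \]
For $i=1$ we have $0\leq t\leq1$. The expression increases with $m\leq g$, so
\[ \psi_1(t)\leq3g^2/2+3g+t\leq n-1, \]
since $g\geq2$. For $i=2$ we have $1\leq t\leq g+1$ and $2m+1\leq g$, so $\psi_2(t)\leq g(g+t)+\mu_2(t)$. This bound is convex in $t$. Its values at the endpoints are $3g(g+1)/2$ and $2g^2+g$, both less than $n$.
\end{proof}

For points of $2J_f(\Q)$ of large Mumford degree, we count the solutions of \eqref{eq_divisible} directly.

\begin{proposition}\label{prop_divisible}
If $\kappa<2g+2$, then $\#\mathcal S_2=o(X^n)$ for every $m\leq g$.
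\end{proposition}
\begin{proof}
Put $\sigma=(\kappa-g)/2$, so that $\sigma<g/2+1$ and $Y\leq X^{2g+2\sigma}$. For large $X$, \eqref{eq_Y_lower} gives $k\leq\sigma$, and hence $2k\leq g+1$. Also $|\Phi|_1\ll Y/X^{2g+1}\leq X^\kappa$. Fix $k$, and restrict to a dyadic range $|\Phi|_1\asymp X^y$ with $0\leq y\leq\kappa$. Since $\deg G\leq g$, equation \eqref{eq_divisible} gives
\begin{equation}\label{eq_series}
(\xi^*)^2\equiv\Phi^*f^*\bmod z^{g+2k}.
\end{equation}

\emph{The number of $\Phi$.} Write $\xi^*(f^*)^{-1/2}=\sum e_jz^j$. By \eqref{eq_sqrt}, the $e_j$ are integers of size $O(X^{\sigma-k+j})$. By \eqref{eq_series}, $\Phi$ is determined by $e_0,\dots,e_{2k-1}$. So there are $O(X^{2k\sigma-k})$ choices for $\Phi$. Alternatively, $\Phi$ has $2k$ coefficients of size $O(X^y)$, of which the first two are $e_0^2$ and $2e_0e_1$. Summing over $e_0\neq0$ shows that there are $O(X^{(2k-1)y+\epsilon})$ choices.

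\emph{The number of $f$ for given $\Phi$.} Choose $c_2,\dots,c_{g+k}$ freely. By \eqref{eq_series}, these determine $\pm\xi$, and then $c_j$ for $g+k<j<g+2k$. The coefficient of $x^g$ in $\xi^2-\Phi f$ is a known integer minus $e_0^2c_{g+2k}$. It equals $0$ or $\pm d^2M$, so its absolute value is a square. By Lemma \ref{lem_squares}, there are $O(X^{g/2+k+\epsilon})$ choices for $c_{g+2k}$. Choosing the remaining coefficients freely, we get $O(X^{n-s+\epsilon})$ polynomials $f$, where
\[ s=\frac g2+k+\sum_{j=g+k+1}^{g+2k-1}j=\Big(k-\frac12\Big)g+\frac{k(3k-1)}2. \]
If $2k\leq g$, then $c_{2g+1}$ is one of the remaining coefficients. Changing it alters $\xi^2-\Phi f$ by a multiple of $\Phi$, and $|\xi^2-\Phi f|_1\ll X^\kappa$. So it has only $O(X^{\kappa-y})$ possible values, and we gain a further factor $X^{\kappa-y-2g-1}$.

It remains to check that the total saves a power of $X$. Note that $2k\sigma-k<k(g+1)$.
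\begin{itemize}
\item If $y\leq\sigma$, then $(2k-1)y\leq(2k-1)\sigma<(k-\frac12)g+2k-1\leq s$, since $(3k-2)(k-1)\geq0$.
\item If $y>\sigma$ and $2k\leq g$, then $\kappa-y-2g-1<\sigma-g-1<-g/2$, and $k(g+1)\leq s+g/2$.
\item If $2k=g+1$, then $k\geq2$, and $s-k(g+1)=(3k^2-5k+1)/2>0$.
\end{itemize}
In each case the saving is bounded below independently of $y$, so we may sum over the dyadic ranges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_degree}, and of Theorem \ref{thm_main} for $g\geq2$]
Let $P\neq0$, and factor its Mumford polynomial into irreducibles as $\prod U_i^{e_i}$. Grouping the points of the divisor into Galois orbits gives $P=\sum e_iQ_i$, where $Q_i\in J_f(\Q)$ has Mumford polynomial $U_i$. We have $h^\dagger(Q_i)\leq h^\dagger(P)+O(1)$. If $P\notin2J_f(\Q)$, then some $Q_i\notin2J_f(\Q)$. Since $n/(m+1/2)$ decreases with $m$, it suffices to treat points with irreducible Mumford polynomial.

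Theorem \ref{thm_degree} now follows from Propositions \ref{prop_density} and \ref{prop_main_count}. For Theorem \ref{thm_main} we also use Proposition \ref{prop_divisible}, noting that $\kappa_g=n/(g+1/2)<2g+2$.
\end{proof}

\subsection{The canonical height}

We return to the original polynomials $f\in\cF_\eta(X)$, and allow any $g\geq1$. Let $P$ be the class of $D-mP_\infty$, with $D$ effective and $m$ minimal. The space
\[ H^0\big(C_f,\cO((2g-1+m)P_\infty-D)\big) \]
has dimension $g$. Restriction to the $2g+1$ points with $y=0$ embeds it in $A_f$, because the line bundle has degree $2g-1$. Let $L_P$ be the image, and put $\ell(P)=\log\covol(L_P\cap\Lambda_P)$, using the norm $\|\cdot\|_P$. By Lemma \ref{lem_house}(2), replacing $\Lambda_P$ by $M_P$ changes this by $O(1)$.

\begin{proposition}\label{prop_height_formula}
Uniformly for $f\in\cF_\eta(X)$ and $P\in J_f(\Q)$, we have
\[ \hat h_\Theta(P)=\ell(P)+\frac{g(g+1)}2\log X+O(1). \]
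\end{proposition}
\begin{proof}
We work with the universal curve $C$ and its Jacobian $J$ over the $\Q$-variety of separable polynomials $f$. Let $\mathcal P$ be the inverse of the Poincar\'e bundle, trivialised along $P_\infty\times J$ and $C\times0$. The direct image $\mathcal E$ of $\mathcal P((2g-1)P_\infty)$ is a vector bundle on $J$ with fibre $L_P$ at $P$. Put $\mathcal M=\det\mathcal E$. By the determinantal description of the theta divisor, $\mathcal M$ restricts to the symmetric bundle $\cO(-\Theta)$ on each $J_f$. Along the zero section it is trivialised by $e_0=1\wedge x\wedge\dots\wedge x^{g-1}$. By the theorem of the cube, there is a unique isomorphism $j\colon\mathcal M^{\otimes4}\to[2]^*\mathcal M$ sending $e_0^{\otimes4}$ to $e_0$.

Let $\iota$ be the hyperelliptic involution. The bundle $\mathcal P\otimes\iota^*\mathcal P$ has a canonical trivialisation, normalised at $P_\infty$. At $P$ it is given by the function $\pm U$. Thus, at each place $v$, the expressions $|u(\omega)^2/U(\omega)|_v^{1/2}$, for $\omega\in\overline\Q_v$ a root of $f$, come from intrinsic norms on the fibres of $\mathcal P$ at the Weierstrass points. These norms vary continuously with $(f,P)\in J(\Q_v)$. Consequently $\|\cdot\|_P$ extends to a continuous metric on $\mathcal E$ over $J(\R)$. Likewise $(L_P\cap\Lambda_P)\otimes\Z_p$, which is the unit ball for the maximum of these norms, extends to a locally constant family of lattices over $J(\Q_p)$.

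Let $\|\cdot\|_v$ be the induced metrics on $\mathcal M$. For a nonzero $e$ in the fibre at $P$, we have $\ell(P)=\sum_v\log\|e\|_v$. Hence
\[ \ell(2P)-4\ell(P)=\sum_v\varepsilon_v(f,P),\qquad\varepsilon_v(f,P):=\log\frac{\|j(e^{\otimes4})\|_v}{\|e\|_v^4}. \]
Each $\varepsilon_v$ is continuous on $J(\Q_v)$. We estimate these terms in three cases.

Suppose that $p$ is odd and $p^2\nmid\Delta(f)$. The Weierstrass model over $\Z_p$ is regular, with geometrically integral fibres. Its relative Jacobian $\mathcal J=\Pic^0$ is smooth and separated with connected fibres \cite[\S9.3, Theorem 1]{BLR}, and $\mathcal J(\Z_p)=J_f(\Q_p)$. The bundles $\mathcal P$ and $\mathcal E$ extend over $\mathcal J$. Since $\Z_p[\theta]$ is maximal, the sections of $\mathcal P$ over the subscheme $y=0$ form the lattice $\Lambda_P\otimes\Z_p$. Restriction to $y=0$ is still injective on the special fibre, for reasons of degree, so the image of $\mathcal E$ is saturated. Thus $\|\cdot\|_p$ is the metric defined by the extension of $\mathcal M$. The divisor of $j$ on $\mathcal J$ is a multiple of the irreducible special fibre, and $j$ is a unit along the zero section. So $j$ extends to an isomorphism, and $\varepsilon_p=0$. This description also shows that $\ell$ is a Weil height for $\Theta$ on $J_f(\Q)$.

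By (b), the other primes are bounded, as are the valuations $v_p(\Delta(f))$. So $(f,P)$ lies in a fixed compact subset of $J(\Q_p)$, and $\varepsilon_p=O(1)$.

At infinity, rescaling $x$ by $X$ identifies $C_f$ with a real curve which, by (a), lies in a fixed compact family. The rescaling multiplies the metric by a constant. Therefore
\[ \varepsilon_\infty(f,P)=\varepsilon_\infty(f,0)+O(1)=-3\log\|e_0\|_\infty+O(1). \]

The function $\ell_0=\ell-\log\|e_0\|_\infty$ thus satisfies $\ell_0(2P)=4\ell_0(P)+O(1)$, uniformly. Tate's telescoping argument gives $\hat h_\Theta=\ell_0+O(1)$. Finally, the roots of $f$ are separated by $\gg X$, so $\|e_0\|_\infty\asymp\prod_{i<g}X^{i-g}=X^{-g(g+1)/2}$.
\end{proof}

\begin{proof}[Proof of the first assertion of Theorem \ref{thm_canonical}]
If $P\notin2J_f(\Q)$, then condition (c) and Minkowski's theorem give $\ell(P)\geq-O(1)$. Hence
\[ \hat h_\Theta(P)\geq\frac{g(g+1)}2\log X-O(1). \]
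By \cite[Theorem 1.4]{LT2}, for $100\%$ of $f$ every nonzero rational point has positive canonical height, so that $J_f(\Q)$ is free. For such $f$, every nonzero point is $2^kP$ with $k\geq0$ and $P\notin2J_f(\Q)$. Its canonical height is $4^k\hat h_\Theta(P)\geq\hat h_\Theta(P)$.
\end{proof}

\subsection{Genus 1}

\begin{proof}[Proof of Theorems \ref{thm_main} and \ref{thm_canonical} for $g=1$]
Let $f\in\cF_\eta(X)$ and $P\neq0$, and put $Y=|G|_X$. The group $L_P\cap M_P$ is generated by $v=NU(\theta)$, which satisfies
\[ \|v\|_P^2\asymp Y/X^2,\qquad(v,v)_P=0,\qquad(v,\theta v)_P=-N^2. \]
By Proposition \ref{prop_height_formula},
\begin{equation}\label{eq_genus1}
2\hat h_\Theta(P)=\log Y+O(1)\leq h^\dagger(P)+\log X+O(1).
\end{equation}

Fix $\epsilon>0$. We count the $f$ having a point $P\notin2J_f(\Q)$ with $Y\leq X^{13/2-\epsilon}$. By (c), the lattice $M_P$ has a basis of vectors of bounded norm. Only finitely many Gram matrices of $(\cdot,\cdot)_P$ arise from such bases. So by Theorem \ref{thm_LT}(2), there is a basis of bounded vectors in which the quadratic form is $2x_1x_3+x_2^2$. In this basis, $\theta$ acts by a traceless self-adjoint integral matrix $T$ with entries $O(X)$.

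Put $w(x,y)=(2x^2,2xy,-y^2)$, which parametrises the isotropic lines. The binary quartic
\[ F_T(x,y)=\big(w(x,y),Tw(x,y)\big)_P \]
has integer coefficients of size $O(X)$. It determines $T$ up to a scalar matrix, so it determines $T$ and $f$. There are coprime integers $r,s$ with $w(r,s)\in\{\pm v,\pm2v\}$. Then $-F_T(r,s)$ is a square, and $\max(|r|,|s|)^4\asymp Y/X^2$.

Suppose that $\max(|r|,|s|)\asymp Q$. There are $O(Q^2)$ choices for $(r,s)$, and $O(X^{1/2}Q^2)$ choices for the square $-F_T(r,s)$. Two quartics with the same value at $(r,s)$ differ by $sx-ry$ times an integral cubic form with coefficients $O(X/Q)$. So the number of quartics is
\[ \ll X^{1/2}Q^4(1+X/Q)^4\ll X^{1/2}Q^4+X^{9/2}. \]
Summing over dyadic $Q$ with $Q^4\ll X^{9/2-\epsilon}$ gives $o(X^5)$, and here $n=5$.

By \eqref{eq_genus1}, for $100\%$ of $f$ we therefore have $\hat h_\Theta(P)>(13/4-\epsilon)\log X$ for all $P\notin2J_f(\Q)$. As in the previous proof, this extends to all $P\neq0$, which completes the proof of Theorem \ref{thm_canonical}. The inequality in \eqref{eq_genus1} then gives Theorem \ref{thm_main} with $\kappa_1=11/2$.
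\end{proof}

\end{document}
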